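\documentclass{article}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{condition}{Condition}
\newtheorem{remark}{Remark}

\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\centerline{\sc \Large The Eyring--Kramers Law for Irreversible Multiscale Diffusions}

\vspace{2pc}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

ABSTRACT. \hspace{1pc} We determine, up to a factor $1+o(1)$, the mean time that a slow-fast diffusion needs to escape over a saddle from a stable equilibrium of its averaged dynamics. The system is fully coupled and irreversible. Nothing is assumed about its invariant measure or about the smoothness of its quasipotential; the main hypothesis is that the most likely escape path is unique and nondegenerate. The prefactor is expressed through two Riccati equations along this path and an integral of correctors for the fast process. We also show that the escape time is asymptotically exponential and that the separatrix is reached in half the mean time. In the absence of a fast variable, the result proves the formula predicted by Bouchet and Reygner for non-Gibbsian diffusions when the path arrives transversally to the separatrix. When the path arrives tangentially that formula degenerates, and we give the constant that replaces it.

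\section{Introduction}

This paper concerns the process $Z=(X,Y)$ in $\R^d\times\T$, with $\T$ a flat torus, that solves
\begin{align}
dX_t&=c(X_t,Y_t)dt+\sqrt\e\,\sigma(X_t,Y_t)dB_t,\label{model}\\
dY_t&=\frac1\e f(X_t,Y_t)dt+\frac1{\sqrt\e}\tau(X_t,Y_t)dB_t.\nonumber
\end{align}
The Wiener process $B$ is multidimensional, and the small parameter $\e$ sets both the strength of the noise and the speed of the fast component $Y$. When $c$ and $\sigma$ do not depend on $y$, the slow component $X$ is an ordinary small-noise diffusion. We call this the single-scale case.

On bounded time intervals $X$ follows an averaged equation $\dot x=\bar c(x)$. If this equation has a sink $x_-$, then $X$ stays near $x_-$ for a long random time $T$ before it escapes over a saddle $x_+$. Such escapes model chemical reactions, genetic switches and transitions between climate regimes. Our aim is the Eyring--Kramers law
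\begin{align}
\E T=(\cK+o(1))e^{\Delta/\e},\qquad\e\to0,\label{goal}
\end{align}
with an explicit constant $\cK$.

The exponent is given by large deviations: $\Delta=V(x_+)$, where $V$ is the quasipotential. See \cite{FW} for a single scale and \cite{BGTV,Kifer,Spil} for slow-fast systems. For reversible single-scale diffusions the prefactor was established in \cite{BEGK,HKN}. It was extended in \cite{BLM,LMS,LM,LeeSeo} to irreversible diffusions that still have a known invariant measure of Gibbs type. Without such a measure, sharp asymptotics are available for the stationary density \cite{Day} and for exit through a boundary to which the drift is transversal \cite{Day,LMN}, where no saddle is involved.

For passage over a saddle with a general drift, the literature consists of formal expansions, from Matkowsky and Schuss \cite{MatS} and Maier and Stein \cite{MS} to Bouchet and Reygner \cite{BR}. The last of these predicts, in the single-scale case and with $a=\sigma\sigma^T$,
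\begin{align}
\cK=\frac{2\pi}\lambda\sqrt{\frac{|\det P_+|}{\det P_-}}\exp\int_{-\infty}^\infty F_t\,dt,\qquad
F_t=\Big(\dv c+(\dv a)\cdot\nabla V+\tfrac12a:\nabla^2V\Big)(\gamma_t).\label{BRformula}
\end{align}
Here $\gamma$ is the most likely escape path, $\lambda$ is the unstable eigenvalue at the saddle, and $P_\pm$ are the limits of $\nabla^2V(\gamma_t)$ as $t\to\pm\infty$. One obstacle to a proof is that $V$ is typically not smooth at the saddle \cite{MS}. Prefactors for systems with a fast jump component have also been computed formally \cite{NC}. We know of no proof of (\ref{goal}) for (\ref{model}), or of (\ref{BRformula}) for a general drift.

We obtain three results. The first is the sharp form of the occupation density near the sink. The second is the law (\ref{goal}) for (\ref{model}), assuming that $\gamma$ is unique and nondegenerate. It comes with the exponential limit law and with the corresponding statement for exit through the separatrix. The third decides when $\cK$ has the form (\ref{BRformula}). It does, with $F_t$ modified by the fast process, if $\gamma$ reaches the saddle transversally to the separatrix. If $\gamma$ arrives tangentially, then (\ref{BRformula}) reads $0\cdot\infty$, although (\ref{goal}) still holds with $0<\cK<\infty$.

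Our slow-fast setting and our use of Poisson correctors follow Gailus and Spiliopoulos \cite{GS}, who study parameter estimation. They expand the slow process to second order about its averaged path by means of Poisson equations. This yields a misspecified Gaussian model, whose covariance is an averaged diffusion matrix transported by the linearized flow, and which is accurate enough to give exact limiting constants. We make a related expansion of the generator about the escape path, after an exponential tilt. At the sink a similar Gaussian model supplies a density, and at the saddle it supplies a crossing probability. We continue both toward each other along $\gamma$, correct them by Poisson equations, and pair them in Dynkin's formula. The corrected crossing probability can be made a subsolution or a supersolution at will. For that reason we never need sharp information on the process, or any smoothness of $V$, near the saddle.

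Several other tools are borrowed. The error-function profile at a saddle is used in \cite{BEGK,LM}, and its construction from an eikonal equation and transport equations appears in \cite{BLM}. Pairing two WKB solutions along a minimal path goes back to Helffer and Sj\"ostrand \cite{HS}. We also use perturbed test functions \cite{Evans} and smooth strict subsolutions in the manner of weak KAM theory \cite{FS}.

Section \ref{S:prelim} states the assumptions. Section \ref{S:occupation} develops the expansion and applies it to the occupation measure. Section \ref{S:main} proves the Eyring--Kramers law, and Section \ref{S:simplified} compares it with (\ref{BRformula}). Section \ref{S:examples} gives examples and Section \ref{S:conclusions} concludes. Geometric lemmata and rough exponential bounds are proved in the Appendix.

\section{Preliminaries and Assumptions}\label{S:prelim}

Throughout, $K$ and $\kappa$ denote positive constants that are independent of $\e$ and may change from line to line. We write $A:B=\tr(A^TB)$ and $\langle g,h\rangle=\int_\T gh\,dy$.

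\begin{condition}\label{C1} (Regularity of Coefficients)
The functions $c,f,\sigma,\tau$ are smooth and bounded together with all their derivatives, and $|\sigma^T\zeta+\tau^T\zeta'|^2\geq\kappa(|\zeta|^2+|\zeta'|^2)$ for all $\zeta,\zeta'$.
\end{condition}

The process will be stopped on leaving a bounded set, so unbounded coefficients may be truncated far away. For $x,p\in\R^d$ consider the operator on $\T$
\begin{align*}
\cL(x,p):=f\cdot\nabla_y+\tfrac12\tau\tau^T:\nabla_y^2+p\cdot(c+\sigma\tau^T\nabla_y)+\tfrac12p\cdot ap,\qquad a:=\sigma\sigma^T,
\end{align*}
and its gradient in $p$, namely $\cL_p:=c+\sigma\tau^T\nabla_y+ap$. The generator of (\ref{model}) is $\cA=\e^{-1}\cL(x,\e\nabla_x)$, with all derivatives written to the right of the coefficients.

By the Krein--Rutman theorem, $\cL(x,p)$ has a simple principal eigenvalue $H(x,p)$, with a positive eigenfunction $\varphi$ and a positive adjoint eigenfunction $\varphi^*$. We normalize them by $\langle\varphi^*,1\rangle=\langle\varphi^*,\varphi\rangle=1$. All three are smooth in their arguments. By the Fredholm alternative, the Poisson equation $(\cL-H)u=g$ is solvable when $\langle\varphi^*,g\rangle=0$, and the adjoint equation is solvable when $\langle\varphi,g\rangle=0$. The solutions may be chosen to depend smoothly on parameters.

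At $p=0$ we have $H=0$ and $\varphi=1$, and $\varphi^*$ is the invariant density of the frozen fast process. Set
\begin{align*}
\bar c(x):=H_p(x,0),\qquad \bar q(x):=H_{pp}(x,0).
\end{align*}
By Lemma \ref{L:H}, these are the averaged drift and the averaged diffusion matrix of \cite{GS}, and $H$ is uniformly convex in $p$. Let $\Lambda(x,\cdot)$ be the Legendre transform of $H(x,\cdot)$. The \textit{action} of an absolutely continuous path $x_t$ is $\int\Lambda(x_t,\dot x_t)dt$. The \textit{quasipotential} $V(x)$ is the infimum of the actions of paths of any finite duration from $x_-$ to $x$, where $x_-$ is the sink in the next condition.

\begin{condition}\label{C2} (A Sink and a Saddle)
$D\subset\R^d$ is bounded and open, and contains two zeros $x_\pm$ of $\bar c$, with Jacobians $J_\pm$.
\begin{enumerate}
\item $J_+$ has a simple eigenvalue $\lambda>0$. Its other eigenvalues, and all those of $J_-$, have negative real part.
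\item There is a smooth function $U_0$ with $\bar c\cdot\nabla U_0<0$ on $\bar D\setminus\{x_-,x_+\}$.
\item There is an open set $O\ni x_-$ with $\bar O\subset D$ which, near $x_+$, is one of the two sides of the local stable manifold of $\bar c$ (the separatrix). Moreover $V>\Delta:=V(x_+)$ on $\partial O\setminus\{x_+\}$.
\end{enumerate}
\end{condition}

Part 2 excludes other recurrent behavior in $\bar D$ and imposes no gradient structure. Part 3 says that the saddle is the cheapest way out, and it implies that $V\geq\Delta$ outside $O$. In a bistable system, $D$ is a large ball from which a neighborhood of the second sink has been removed, and $O$ is a bounded part of the basin of $x_-$.

An \textit{instanton} is a path $\gamma:\R\to\R^d$ of action $\Delta$ with limits $\gamma_{\pm\infty}=x_\pm$. The points $(x_\pm,0)$ are hyperbolic equilibria of Hamilton's equations $\dot x=H_p$, $\dot p=-H_x$. Lemma \ref{L:instanton} shows that an instanton lifts to an orbit $(\gamma_t,p_t)$ lying in the unstable manifold of $(x_-,0)$ and in the stable manifold of $(x_+,0)$.

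\begin{condition}\label{C3} (Nondegenerate Instanton)
There is exactly one instanton up to time shifts. Along it, the tangent spaces of these two manifolds have only the direction of the orbit in common.
\end{condition}

This is the usual hypothesis of Laplace's method, a unique nondegenerate minimum, stated in path space. By Lemma \ref{L:instanton}, the two tangent spaces are the graphs of symmetric matrices $P_t$ and $-N_t$ respectively. Both solve the Riccati equation
\begin{align}
\dot M+H_{xx}+H_{xp}M+MH_{px}+MH_{pp}M=0\label{riccati}
\end{align}
along $(\gamma_t,p_t)$, where $(H_{px})_{ij}=\partial_{p_i}\partial_{x_j}H$ and $H_{xp}=H_{px}^T$. The matrix $Q_t:=P_t+N_t$ is positive semidefinite, and Condition \ref{C3} says that its kernel is $\R\dot\gamma_t$. We write $\det'Q_t$ for the product of its $d-1$ nonzero eigenvalues. The boundary values are
\begin{align*}
P_{-\infty}=P_-:=\Big(\int_0^\infty e^{sJ_-}\bar q(x_-)e^{sJ_-^T}ds\Big)^{-1},\qquad N_{+\infty}=\ell\ell^T,
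\end{align*}
where $J_+^T\ell=\lambda\ell$, $\ell\cdot\bar q(x_+)\ell=2\lambda$, and $\ell$ points out of $O$.

We end with notation. For a smooth function $S(x)$, a subscript $S$ means evaluation at $p=\nabla S(x)$, as in $\cL_S$, $H_S$, $\varphi_S$, and we put $v_S:=H_p(x,\nabla S)$. The symbol $\cD$ stands for either $D$ or $O$, and $T$ is the exit time of $X$ from $\cD$. For a starting point $z=(x,y)\in\cD\times\T$, the mean exit time and the normalized occupation measure are
\begin{align*}
m(z):=\E_zT<\infty,\qquad \nu_z(\cdot):=\frac1{m(z)}\E_z\int_0^T1\{Z_t\in\cdot\}dt.
\end{align*}
For smooth $\psi$, Dynkin's formula reads
\begin{align}
\int\cA\psi\,d\nu_z=\frac{\E_z\psi(Z_T)-\psi(z)}{m(z)}.\label{dynkin}
\end{align}
Subsets of $\R^d$ are identified with their products with $\T$. We fix $\rho\in(0,\Delta/8)$ small enough for Lemmata \ref{L:local} and \ref{L:rough}.

\section{Asymptotic Behavior of the Occupation Measure}\label{S:occupation}

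We first expand the generator after an exponential tilt. For smooth $S(x)$ and $u(x,y)$,
\begin{align}
\e\,e^{-S/\e}\cA(e^{S/\e}u)&=\cL_Su+\e\cM_Su+\tfrac12\e^2a:\nabla_x^2u,\label{conj}\\
\cM_Su&:=\cL_p(x,\nabla S)\cdot\nabla_xu+\tfrac12(a:\nabla^2S)u.\nonumber
\end{align}
Taking formal adjoints gives the expansion of $\e\,e^{S/\e}\cA^*(e^{-S/\e}g)$. Define
\begin{align}
\omega_S:=\langle\varphi_S^*,\cM_S\varphi_S\rangle,\qquad
\beta(x,p):=\sum_{i=1}^d\big\langle\varphi^*,\ \cL_{p_i}\partial_{x_i}\varphi-H_{x_i}\partial_{p_i}\varphi\big\rangle.\label{beta}
\end{align}
Note that $\beta(x,0)=0$, and that $\beta\equiv0$ in the single-scale case, where $\varphi\equiv1$.

\begin{lemma}\label{L:expansion} (Corrected Expansion)
Assume Condition \ref{C1}, and let $S$ and $A$ be smooth functions on an open subset of $\R^d$. Then
\begin{align}
\langle\varphi_S^*,\cM_S(A\varphi_S)\rangle=v_S\cdot\nabla A+\omega_SA,\qquad
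\langle\varphi_S,\cM_S^*(A\varphi_S^*)\rangle=-\dv(Av_S)+\omega_SA.\label{transport}
\end{align}
There are smooth $u_1,g_1$ such that $u=A\varphi_S+\e u_1$ and $g=A\varphi_S^*+\e g_1$ satisfy, locally uniformly,
\begin{align*}
e^{-S/\e}\cA(e^{S/\e}u)&=\e^{-1}H_Su+(v_S\cdot\nabla A+\omega_SA)\varphi_S+O(\e),\\
e^{S/\e}\cA^*(e^{-S/\e}g)&=\e^{-1}H_Sg+(-\dv(Av_S)+\omega_SA)\varphi_S^*+O(\e).
\end{align*}
At any point where the gradient of $x\mapsto H_S(x)$ vanishes,
\begin{align}
\omega_S=\tfrac12H_{pp}(x,\nabla S):\nabla^2S+\beta(x,\nabla S).\label{omega}
\end{align}
\end{lemma}

\begin{proof}
Differentiate $(\cL-H)\varphi=0$ once and twice in $p$, and pair with $\varphi^*$. This gives $H_p=\langle\varphi^*,\cL_p\varphi\rangle$ and
\begin{align*}
H_{p_ip_j}=\big\langle\varphi^*,\ a_{ij}\varphi+(\cL_{p_i}-H_{p_i})\partial_{p_j}\varphi+(\cL_{p_j}-H_{p_j})\partial_{p_i}\varphi\big\rangle.
\end{align*}
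The formula for $H_p$ gives the first identity in (\ref{transport}), and the second is its formal adjoint in $x$. The formula for $H_{pp}$ and the chain rule give
\begin{align*}
\omega_S=\tfrac12H_{pp}:\nabla^2S+\beta+(H_x+\nabla^2S\,H_p)\cdot\langle\varphi^*,\nabla_p\varphi\rangle,
\end{align*}
which proves (\ref{omega}). By (\ref{transport}), the Poisson equation
\begin{align*}
(\cL_S-H_S)u_1=(v_S\cdot\nabla A+\omega_SA)\varphi_S-\cM_S(A\varphi_S)
\end{align*}
is solvable. Substituting its solution in (\ref{conj}) gives the first expansion. The adjoint Poisson equation gives the second.
\end{proof}

By Lemma \ref{L:local}, on $\{V\leq4\rho\}$ the function $V$ is smooth, $H_V=0$, the flow $\phi_t$ of $v_V$ contracts exponentially to $x_-$ as $t\to-\infty$, and $F:=\dv v_V-\omega_V$ vanishes at $x_-$. Therefore
\begin{align*}
C(x):=\exp\Big(-\int_{-\infty}^0F(\phi_tx)dt\Big)
\end{align*}
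is smooth and positive, with $\dv(Cv_V)=\omega_VC$ and $C(x_-)=1$.

\begin{theorem}\label{T:density} (Occupation Density near the Sink)
Assume Conditions \ref{C1} and \ref{C2}. For $z\in\{V=4\rho\}$, the measure $\nu_z$ has on $\{V\leq\rho\}$ the density
\begin{align*}
\varrho=(1+o(1))\,n_\e\,C\varphi_V^*e^{-V/\e},\qquad n_\e:=(2\pi\e)^{-d/2}\sqrt{\det P_-}.
\end{align*}
The error is uniform on $\{V\leq\rho\}$ and uniform in $z$.
\end{theorem}

\begin{proof}
By (\ref{dynkin}) and elliptic regularity, $\nu_z$ has a smooth density $\varrho\geq0$ on $\{V<4\rho\}$, and $\cA^*\varrho=0$ there. In the variables $(x/\e,y)$ the operator $\e\cA^*$ is uniformly elliptic, with coefficients bounded in $C^1$ uniformly in $\e$. Harnack's inequality \cite[Theorem 8.20]{GT} and Lemma \ref{L:rough}(i) thus give
\begin{align}
\varrho\leq e^{(-V+o(1))/\e}\quad\text{on }\{V\leq3\rho\}.\label{roughdensity}
\end{align}

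\textit{Step 1: an approximate solution.} We construct $G_k=e^{-V/\e}\sum_{j\leq k}\e^jg_j$ on $\{V\leq4\rho\}$, with $g_0=C\varphi_V^*$, such that
\begin{align*}
\cA^*G_k=\e^ke^{-V/\e}(R_k+O(\e))
\end{align*}
for a smooth $R_k$. Lemma \ref{L:expansion} and the adjoint of (\ref{conj}) do this for $k=1$.

Given $G_k$, put $r=\langle\varphi_V,R_k\rangle$. If $\chi(x)$ is a cutoff equal to $1$ near $x_-$, then $\int\chi\cA^*G_k=\int G_k\cA\chi$ is exponentially small. Laplace's method and $\varphi_V(x_-,\cdot)=1$ then force $r(x_-)=0$. Hence $C_k(x):=C(x)\int_{-\infty}^0(r/C)(\phi_tx)dt$ is smooth and solves $\dv(C_kv_V)-\omega_VC_k=r$. Add $C_k\varphi_V^*$ to $g_k$. This leaves the lower orders unchanged and, by (\ref{transport}), makes the new $R_k$ orthogonal to $\varphi_V$. Solving $\cL_V^*g_{k+1}=-R_k$ completes the induction.

Take $k=d+2$ and $G:=n_\e G_k$. Then $G$ is comparable to $n_\e e^{-V/\e}$, $|\cA^*G|\leq K\e^kG$, and $\int_{\{V\leq2\rho\}}G\to1$. We must show that $h:=\varrho/G\to1$ on $\{V\leq\rho\}$.

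\textit{Step 2: convergence at distance $O(\sqrt\e)$ from $x_-$.} Since $\cA^*(Gh)=0$, the product rule gives
\begin{align*}
G\,\big|\sqrt\e\,\sigma^T\nabla_xh+\e^{-1/2}\tau^T\nabla_yh\big|^2=\cA^*(Gh^2)+h^2\cA^*G.
\end{align*}
Integrate this against a nonnegative cutoff that equals $1$ on $\{V\leq2\rho\}$ and is supported in $\{V<3\rho\}$. By (\ref{roughdensity}), $Gh^2$ is exponentially small where $2\rho\leq V\leq3\rho$. So, with integrals over $\{V\leq2\rho\}$,
\begin{align*}
\int\big(\e|\nabla_xh|^2+|\nabla_yh|^2\big)G\leq K\e^k\int h^2G+e^{-\kappa/\e}.
\end{align*}
The function $V$ is uniformly convex on this convex set. By the Brascamp--Lieb inequality \cite{BL}, $e^{-V/\e}dx$ has Poincar\'e constant $O(\e)$ there. Taking the product with $\T$ and changing the density by a bounded factor, we see that the left side is at least $\kappa\int(h-\bar h)^2G$, where $\bar h=\int\varrho/\int G$. Lemma \ref{L:rough}(i) gives $\bar h\to1$. It follows that $\int(h-\bar h)^2G\leq K\e^k$.

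Fix $R>0$. On the $\e$-neighborhood of $\{V\leq R\e\}$, the function $G$ is comparable to $\e^{-d/2}$. Apply the interior $L^2$--$L^\infty$ estimate \cite[Theorem 8.17]{GT} to $\varrho-\bar hG$ in the variables $(x/\e,y)$. It gives $|h-\bar h|\leq K\e^{k/2-d/4}$ on $\{V\leq R\e\}$. Thus $\delta_\e:=\sup_{\{V\leq R\e\}}|h-1|\to0$.

\textit{Step 3: propagation outward.} Let $G'$ and $G''$ be the functions $e^{-S/\e}g$ of Lemma \ref{L:expansion} for $(S,A)=(V,CV)$ and $(S,A)=(V/2,1)$ respectively. Then
\begin{align*}
\cA^*G'=e^{-V/\e}\big(-C\varphi_V^*\,v_V\cdot\nabla V+O(\e)\big),\qquad \cA^*G''=\big(\e^{-1}H_{V/2}+O(1)\big)G''.
\end{align*}
We have $v_V\cdot\nabla V\geq\kappa V$ by Lemma \ref{L:local}, and $H_{V/2}\leq-\kappa V$ by uniform convexity of $H$. So we may fix $R$ such that, on $\{R\e\leq V\leq2\rho\}$,
\begin{align*}
G'>0,\qquad\cA^*G'\leq-\e\,e^{-V/\e},\qquad\cA^*G''\leq0.
\end{align*}
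Consider on this region
\begin{align*}
g_\pm:=\delta_\e G+\sqrt\e\,n_\e G'+e^{-2\rho/(3\e)}G''\pm(\varrho-G).
\end{align*}
For small $\e$ we have $\cA^*g_\pm\leq0$, because $k\geq2$. On the inner boundary $g_\pm\geq0$ by the definition of $\delta_\e$. On the outer boundary $g_\pm\geq0$ by (\ref{roughdensity}), since the third term is of order $e^{-5\rho/(3\e)}$ there. As $G'$ is a positive strict supersolution, $g_\pm/G'$ has no negative interior minimum, and so $g_\pm\geq0$. Dividing by $G$, we obtain $|h-1|\leq\delta_\e+K\sqrt\e+Ke^{-\rho/(6\e)}$ on $\{V\leq\rho\}$.
\end{proof}

\section{The Mean Escape Time}\label{S:main}

Near the saddle, the Gaussian model, which resembles that of \cite{GS}, is $dX=J_+(X-x_+)dt+\sqrt\e\,\bar q(x_+)^{1/2}d\tilde B$. In this model, the probability of eventually leaving on the far side of the separatrix is $\mathcal N(\ell\cdot(x-x_+)/\sqrt\e)$, where $\mathcal N$ is the standard normal distribution function. This is only motivation. We now correct this function so that it can be used in (\ref{dynkin}).

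Fix $t_0<t_1$ with $V(\gamma_{t_1})<\rho$. Lemma \ref{L:instanton} provides an open set $\Omega\supset\gamma([t_0,\infty])$ and a smooth solution $W=\xi^2/2$ of $H(x,-\nabla W)=0$ on it. Here $\xi$ is smooth, $\nabla\xi(x_+)=\ell$, and $\Omega\cap O=\{\xi<0\}$. The flow of $w:=v_{-W}$ keeps $\Omega$ invariant in forward time and attracts it to $x_+$.

\begin{lemma}\label{L:crossing} (Corrected Crossing Probability)
Assume Conditions \ref{C1}--\ref{C3}. For each $\eta\in\R$ there is a smooth function $\psi_\eta=\mathcal N(\xi/\sqrt\e)+O(\sqrt\e)$ on $\Omega\times\T$ with
\begin{align}
\cA\psi_\eta=\sqrt{\e/2\pi}\;e^{-W/\e}\big(\eta\varphi_{-W}+O(\e)\big).\label{sign}
\end{align}
These estimates are locally uniform, and $\nabla_y\psi_\eta$ and $\e\nabla_x\psi_\eta$ are locally bounded uniformly in $\e$. On $\{\xi\neq0\}$,
\begin{align}
\psi_\eta-1_{\{\xi>0\}}=\sqrt{\e/2\pi}\;e^{-W/\e}\big(A_\eta\varphi_{-W}+\e\tilde u_\e\big),\label{mills}
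\end{align}
where $\tilde u_\e$ converges locally in $C^2$ and $A_\eta(x)$ is affine in $\eta$. Finally, $w\cdot\nabla A_0+\omega_{-W}A_0=0$, and $|\xi|A_0\to1$ along $\gamma_t$ as $t\to\infty$.
\end{lemma}

\begin{proof}
We omit the subscript $-W$ and look for
\begin{align*}
\psi_\eta=\mathcal N(\xi/\sqrt\e)+\sqrt{\e/2\pi}\;e^{-W/\e}(u_0+\e u_1).
\end{align*}
Put $b:=c\cdot\nabla\xi-\frac12\xi\,\nabla\xi\cdot a\nabla\xi$. By (\ref{conj}),
\begin{align*}
\sqrt{2\pi\e}\;e^{W/\e}\cA\psi_\eta=(b+\cL u_0)+\e\big(\cL u_1+\cM u_0+\tfrac12a:\nabla^2\xi\big)+O(\e^2).
\end{align*}
Since $p=-\xi\nabla\xi$, we have $\cL1=-\xi b$. Since $\varphi=1$ at $p=0$, the function $(1-\varphi)/\xi$ is smooth across $\{\xi=0\}$. The first bracket therefore vanishes for
\begin{align*}
u_0=(1-\varphi)/\xi+\alpha\varphi,
\end{align*}
whatever the function $\alpha(x)$. By (\ref{transport}), the Poisson equation for $u_1$ that makes the second bracket equal to $\eta\varphi$ is solvable provided that
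\begin{align*}
w\cdot\nabla\alpha+\omega\alpha=r_\eta:=\eta-\big\langle\varphi^*,\ \cM\big((1-\varphi)/\xi\big)+\tfrac12a:\nabla^2\xi\big\rangle.
\end{align*}
Let $x_t$ be the $w$-orbit of $x$. It converges to $x_+$ exponentially fast, its derivatives in $x$ decay exponentially, and $\omega(x_+)=-\lambda<0$ by Lemma \ref{L:local}. Hence
\begin{align*}
\alpha(x)=-\int_0^\infty r_\eta(x_t)\exp\Big(\int_0^t\omega(x_s)ds\Big)dt
\end{align*}
is a smooth solution on $\Omega$. This proves (\ref{sign}), and the bounds on derivatives are clear from the form of $\psi_\eta$.

The asymptotic series of the Gaussian tail gives (\ref{mills}) with $A_\eta=\alpha-1/\xi$, whence $|\xi|A_0\to1$ along $\gamma$. Insert (\ref{mills}) into (\ref{conj}) for $\eta=0$ and compare with (\ref{sign}). In the limit we get $\cL\tilde u_0+\cM(A_0\varphi)=0$. Pairing with $\varphi^*$ gives the equation for $A_0$.
\end{proof}

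We can now define the prefactor. With $H$ and $\beta$ evaluated at $(\gamma_t,p_t)$, set
\begin{align}
F_t:=\tr H_{xp}+\tfrac12H_{pp}:P_t-\beta,\qquad
\tilde P_t:=P_t+N_t-\frac{p_tp_t^T}{2(\Delta-V(\gamma_t))},\label{Fdef}
\end{align}
and
\begin{align}
\cK:=\frac{2\pi}\lambda\lim_{t\to\infty}\sqrt{\frac{|\det\tilde P_t|}{\det P_-}}\;\exp\int_{-\infty}^tF_s\,ds.\label{Kdef}
\end{align}
By (\ref{omega}), $F_t=F(\gamma_t)$ for $t\leq t_1$. So the integral converges at $-\infty$, and $C_t:=\exp(-\int_{-\infty}^tF_sds)$ equals $C(\gamma_t)$ for $t\leq t_1$.

\begin{theorem}\label{T:main} (Eyring--Kramers Law)
Assume Conditions \ref{C1}--\ref{C3}. The limit (\ref{Kdef}) exists and lies in $(0,\infty)$. Let $\theta=1$ if $\cD=D$ and $\theta=\frac12$ if $\cD=O$. Let $\mathcal C$ be a compact set of points whose forward orbits under $\bar c$ stay in $\cD$ and converge to $x_-$. Then, uniformly in $z\in\mathcal C\times\T$,
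\begin{align*}
\E_zT=(\theta\cK+o(1))\,e^{\Delta/\e}.
\end{align*}
Moreover, $T/\E_zT$ converges in distribution, with all its moments, to an exponential random variable of mean one.
\end{theorem}

\begin{proof}
Lemma \ref{L:flux} shows that the limit exists in $(0,\infty)$ and that
\begin{align}
\frac{\sqrt{\det P_-}}{2\pi}\cdot\frac{C_tA_0(\gamma_t)|\dot\gamma_t|}{\sqrt{\det'Q_t}}=\frac1\cK\qquad\text{for all }t\geq t_0.\label{flux}
\end{align}
In Steps 1--3 we take $z\in\{V=4\rho\}$, and all estimates are uniform in such $z$.

\textit{Step 1: the test function.} Choose $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ near $\gamma([t_1,\infty])$ and to $0$ near $\gamma([-\infty,t_0])$. For $r>0$, let $E$ be the closed $r$-neighborhood of $\partial O$ with the interior of $\{\chi=1\}$ removed. By Condition \ref{C2} we can fix $r$ so that $V\geq\Delta+\kappa$ on $E$. We also take $r$ smaller than the distance from $\partial O$ to $\partial D\cup\{V\leq4\rho\}$. Let $\zeta(x)$ be a smooth function equal to the indicator of $\R^d\setminus O$ at distance more than $r/2$ from $\partial O$. For $0<|\eta|\leq1$ set
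\begin{align*}
\psi:=\chi\psi_\eta+(1-\chi)\zeta.
\end{align*}
Then $\psi(z)\to0$, and $\psi=1$ on $\partial D$. On $\partial O\setminus E$ we have $\chi=1$ and $\xi=0$, so that $\psi=\frac12+O(\sqrt\e)$. By Lemma \ref{L:rough}(i), $\mathbb P_z(X_T\in E)/m(z)=o(e^{-\Delta/\e})$. For both choices of $\cD$, (\ref{dynkin}) therefore gives
\begin{align}
\int\cA\psi\,d\nu_z=\frac{\theta+o(1)}{m(z)}+o(e^{-\Delta/\e}).\label{left}
\end{align}
We decompose
\begin{align*}
\cA\psi=\chi\cA\psi_\eta+\mathcal R,\qquad \mathcal R:=[\cA,\chi](\psi_\eta-\zeta)+(1-\chi)\cA\zeta,
\end{align*}
where $[\cA,\chi]u=\nabla\chi\cdot(cu+\sigma\tau^T\nabla_yu+\e a\nabla_xu)+\frac\e2(a:\nabla^2\chi)u$.

\textit{Step 2: the integral of $\mathcal R$.} On $E$ we have $\mathcal R=O(1)$, so $E$ contributes $o(e^{-\Delta/\e})$ by Lemma \ref{L:rough}(i). Off $E$ only the commutator remains. It is supported where $\nabla\chi$ is, and there $\zeta=1_{\{\xi>0\}}$ locally and $|\xi|\geq\kappa$. By (\ref{mills}),
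\begin{align*}
\mathcal R=\sqrt{\e/2\pi}\;e^{-W/\e}\big(A_\eta\nabla\chi\cdot\cL_p(x,-\nabla W)\varphi_{-W}+O(\e)\big).
\end{align*}
By Lemma \ref{L:instanton}(ii), on the support of $\nabla\chi$ and outside any fixed neighborhood of $\gamma([t_0,t_1])$, we have $V+W\geq\Delta+\kappa$. This part also contributes $o(e^{-\Delta/\e})$, by Lemma \ref{L:rough}(i).

What is left is a thin tube around $\gamma([t_0,t_1])$, where Theorem \ref{T:density} applies. There $V+W$ is smooth, equals $\Delta$ on $\gamma$, and has Hessian $Q_t$ at $\gamma_t$. On $\gamma$ we have $\nabla V=-\nabla W=p_t$, so the integral in $y$ gives $\langle\varphi^*,\cL_p\varphi\rangle=\dot\gamma_t$. Laplace's method in the $d-1$ normal directions yields
\begin{align*}
e^{\Delta/\e}\int\mathcal R\,d\nu_z\longrightarrow\frac{\sqrt{\det P_-}}{2\pi}\int_{t_0}^{t_1}\frac{C_tA_\eta(\gamma_t)|\dot\gamma_t|}{\sqrt{\det'Q_t}}\,\frac d{dt}\chi(\gamma_t)\,dt=\frac1\cK+O(\eta).
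\end{align*}
The last equality uses (\ref{flux}) and the fact that $A_\eta$ is affine in $\eta$.

\textit{Step 3: the sign of the remaining term.} By (\ref{sign}), $\eta\chi\cA\psi_\eta\geq0$ for small $\e$. So (\ref{left}) and Step 2 give
\begin{align*}
\liminf_{\e\to0}\frac{\theta e^{\Delta/\e}}{m(z)}\geq\frac1\cK-K\eta\quad(\eta>0),\qquad
\limsup_{\e\to0}\frac{\theta e^{\Delta/\e}}{m(z)}\leq\frac1\cK+K|\eta|\quad(\eta<0).
\end{align*}
Letting $\eta\to0$ shows that $m(z)\sim m_\e:=\theta\cK e^{\Delta/\e}$ uniformly on $\{V=4\rho\}$.

\textit{Step 4: other starting points, and higher moments.} Let $T'$ be the hitting time of $\{V=4\rho\}\cup\partial\cD$. The strong Markov property and Lemma \ref{L:rough}(ii) give
\begin{align*}
m(z)=\big(\mathbb P_z(T'<T)+o(1)\big)m_\e\quad\text{uniformly on }\cD\times\T.
\end{align*}
Let $\Phi$ be the corrector of Lemma \ref{L:H} at $p=0$. By It\^o's formula, $X_t+\e\Phi(X_t,Y_t)$ has drift $\bar c(X_t)+O(\e)$ and diffusion coefficient $O(\sqrt\e)$. By Gronwall's inequality, $X$ converges in probability to the averaged orbit on bounded time intervals, uniformly in $z\in\mathcal C\times\T$. Hence $\mathbb P_z(T'<T)\to1$ uniformly there, which proves the formula for the mean.

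Kac's formula reads $\E_zT^j=j\,m(z)\int\E_{z'}T^{j-1}\nu_z(dz')$. It gives $\E_zT^j\leq(j!+o(1))m_\e^j$ for all $z$. For $z\in\{V\leq4\rho\}$ we have $m(z)\sim m_\e$ and, by Lemma \ref{L:rough}(i), $\nu_z(V\leq4\rho)\to1$. Induction on $j$ gives the matching lower bound on this set, and the Markov property at $T'$ extends it to $\mathcal C$. The exponential law is determined by its moments.
\end{proof}

\begin{remark}
In the bistable case, let $D$ be a large ball minus a closed ball $\mathcal B$ around the second sink, and suppose that $V>\Delta$ on the outer sphere. By Lemma \ref{L:rough}(i) and Theorem \ref{T:main}, exit through that sphere has probability $o(1)$. By the Markov property, the mean hitting time of $\mathcal B$ in the whole space is then also $(\cK+o(1))e^{\Delta/\e}$, provided that the mean return time from the outer sphere to $\mathcal B\cup\{V\leq4\rho\}$ is $O(e^{\Delta/\e})$.
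\end{remark}

\section{A Simplified Prefactor}\label{S:simplified}

The two factors under the limit in (\ref{Kdef}) need not have finite positive limits separately. Whether they do depends on the direction $e_t:=\dot\gamma_t/|\dot\gamma_t|$ in which the instanton arrives. Recall that $\ell$ is normal to the separatrix at $x_+$.

\begin{theorem}\label{T:BR} (Range of Validity of the Bouchet--Reygner Formula)
Assume Conditions \ref{C1}--\ref{C3}. Then $P_t$ is bounded as $t\to\infty$, and the following hold.
\begin{enumerate}
\item[(a)] Suppose that $e_t\to e$ with $\ell\cdot e\neq0$. Then $P_t$ converges to an invertible solution $P_+$ of $J_+^TP+PJ_++P\bar q(x_+)P=0$, and
\begin{align*}
\cK=\frac{2\pi}\lambda\sqrt{\frac{|\det P_+|}{\det P_-}}\;\exp\int_{-\infty}^\infty F_t\,dt.
\end{align*}
\item[(b)] The hypothesis of (a) holds whenever all stable eigenvalues of $J_+$ have real part less than $-\lambda$.
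\item[(c)] If $\ell\cdot e_t\to0$, then $\det P_t\to0$ and $\int_{-\infty}^tF_sds\to+\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $L_t:=\nabla w(\gamma_t)=H_{px}-H_{pp}N_t$. By Lemma \ref{L:local}, it converges exponentially fast to the stable matrix $L=J_+-\bar q(x_+)\ell\ell^T$. Subtracting the two Riccati equations gives
\begin{align*}
\dot Q=-L_t^TQ-QL_t-QH_{pp}Q.
\end{align*}
Let $\Sigma_t$ solve the covariance equation $\dot\Sigma=L_t\Sigma+\Sigma L_t^T+H_{pp}$, starting from the pseudoinverse of $Q_{t_0}$. Then $\Sigma_t$ converges to the positive definite matrix $\int_0^\infty e^{sL}\bar q(x_+)e^{sL^T}ds$.

The matrix $M:=Q\Sigma Q-Q$ vanishes at $t_0$ and solves $\dot M=-(L_t+H_{pp}Q)^TM-M(L_t+H_{pp}Q)$, so it vanishes identically. Thus $Q_te_t=0$, and $Q_t\Sigma_tu=u$ for $u\perp e_t$. For large $t$ these relations determine $Q_t$:
\begin{align*}
Q_t=\Sigma_t^{-1}-\frac{\Sigma_t^{-1}e_te_t^T\Sigma_t^{-1}}{e_t\cdot\Sigma_t^{-1}e_t}.
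\end{align*}
Hence $Q_t$ and $P_t$ are bounded, they converge if $e_t$ does, and $\det'Q_t$ stays in a compact subset of $(0,\infty)$. By (\ref{detP}),
\begin{align*}
|\det\tilde P_t|=\det{}'Q_t\,(\nabla\xi(\gamma_t)\cdot e_t)^2,\qquad\text{while}\qquad\tilde P_t-P_t=(\xi\nabla^2\xi)(\gamma_t)\to0.
\end{align*}
Since the limit (\ref{Kdef}) is finite and positive, (a) and (c) follow. The equation for $P_+$ is the limit of (\ref{riccati}).

For (b), the vector $u_t=e^{\lambda t}\dot\gamma_t$ solves $\dot u=(L+\lambda+O(e^{-\kappa t}))u$. The matrix $L+\lambda$ has a simple eigenvalue $0$, and its other eigenvalues have negative real part. By Duhamel's formula and Gronwall's inequality, $u_t$ converges. Along $\gamma$, Lemma \ref{L:local} gives $\dot\xi=(-\lambda+O(e^{-\kappa t}))\xi$, and $\xi\neq0$. Therefore $\ell\cdot u_\infty=\lim e^{\lambda t}\dot\xi\neq0$.
\end{proof}

In the single-scale case, $H=c\cdot p+\frac12p\cdot ap$ and $\beta=0$, so that $F_t=\dv c+(\dv a)\cdot p_t+\frac12a:P_t$. If $V$ is a smooth solution of $H(x,\nabla V)=0$ near $\gamma(\R)$, as is assumed in \cite{BR}, then $\nabla V(\gamma_t)=p_t$. Its Hessian solves (\ref{riccati}) and agrees with $P_t$ near $-\infty$, hence for all $t$. So Theorem \ref{T:BR}(a) is exactly (\ref{BRformula}). The comparison of eigenvalues in (b) was singled out, for $d=2$, in the formal analysis of \cite{MS}, where tangential arrival is found to be typical when the inequality is reversed.

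\section{Examples}\label{S:examples}

Consider first one slow variable coupled to any fast process satisfying Condition \ref{C1}. Assume Condition \ref{C2}, with $x_-<x_+$. For $x\in(x_-,x_+)$ the equation $H(x,p)=0$ has exactly one nonzero root $p(x)$. The instanton is the orbit of $\dot x=H_p(x,p(x))$, so Condition \ref{C3} is automatic and Theorem \ref{T:BR}(a) applies. Since $P_\pm=-2\bar c'(x_\pm)/\bar q(x_\pm)$, we get $\Delta=\int_{x_-}^{x_+}p\,dx$ and
\begin{align*}
\cK=\frac{2\pi}{\sqrt{|\bar c'(x_-)|\,\bar c'(x_+)}}\sqrt{\frac{\bar q(x_-)}{\bar q(x_+)}}\;\exp\int_{x_-}^{x_+}\frac{H_{xp}+\frac12H_{pp}\,p'-\beta}{H_p}(x,p(x))\,dx.
\end{align*}
In the single-scale case $p=-2c/a$ and the exponential equals $a(x_+)/a(x_-)$. This agrees with the exact double-integral formula for the mean exit time.

The second example shows that case (c) of Theorem \ref{T:BR} occurs. Take $d=2$, $\sigma$ the identity, and
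\begin{align*}
c(x)=\big(b(x_1),\ g(x_1)-\mu x_2\big),\qquad b(s)=s-s^3,\qquad0<\mu<1,
\end{align*}
truncated far away. Here $g\geq0$ is a nonzero smooth function with compact support in $(-1,0)$. Then $x_-=(-1,0)$, $x_+=(0,0)$ and $\lambda=1$. We may take $U_0=K(x_1^4/4-x_1^2/2)+x_2^2$ with $K$ large. A path from $x_-$ to the line $\{x_1=0\}$ that stays in the untruncated region has action
\begin{align*}
\frac12+\frac12\int(\dot x_1+b(x_1))^2dt+\frac12\int(\dot x_2+\mu x_2-g(x_1))^2dt.
\end{align*}
So $\Delta=\frac12$, and the unique instanton makes both integrands vanish. If $V(0,x_2)=\frac12$, a limit of minimizing paths is a bounded solution of the same two equations on $(-\infty,0]$ with $x_1\equiv0$, and this forces $x_2=0$. Thus Condition \ref{C2} holds with $O=(-2,0)\times(-R,R)$ for large $R$, and $D$ a larger box.

To check nondegeneracy, note that $\dot p_2=\mu p_2$. A solution of the linearized equations that decays in both time directions thus has $\delta p_2=0$. Its component $(\delta x_1,\delta p_1)$ is then a multiple of that of the orbit. After subtracting this multiple we are left with $\delta\dot x_2=-\mu\,\delta x_2$, so that $\delta x_2=0$.

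For large $t$, the coordinates of $\dot\gamma_t$ are of exact orders $e^{-t}$ and $e^{-\mu t}$. The instanton is therefore tangent to the separatrix, and (\ref{BRformula}) reads $0\cdot\infty$. Yet the first coordinate is autonomous and obeys the ordinary Kramers law. The degeneracy lies in the formula, and (\ref{Kdef}) removes it.

\section{Conclusions}\label{S:conclusions}

We have proved the Eyring--Kramers law for fully coupled slow-fast diffusions without reversibility or a known invariant measure. The fast process affects the prefactor through the effective Hamiltonian and through the corrector term (\ref{beta}). For a single scale, the result confirms the Bouchet--Reygner formula for transversal arrival and replaces it for tangential arrival.

The proof uses compactness of the fast space and joint nondegeneracy of the noise. The case $\sigma=0$ would require, among other changes, a substitute for the Poincar\'e inequality in Theorem \ref{T:density}. We have not treated degenerate instantons, for which the prefactor should contain a power of $\e$, or the homogenization regime of \cite{GS}.

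\section*{Appendix}

Conditions \ref{C1} and \ref{C2} are assumed throughout.

\subsection*{A.1 Lemmata on the Hamiltonian and the Equilibria}

\begin{lemma}\label{L:H}
Let $u=\log\varphi$, $\Phi=\nabla_pu$, and $\mathcal G=\varphi^{-1}(\cL-H)\varphi$. Then
\begin{align*}
\mathcal G\Phi=H_p-c-\sigma(\sigma^Tp+\tau^T\nabla_yu),\qquad
H_{pp}=\big\langle\varphi\varphi^*,(\sigma+\nabla_y\Phi\,\tau)(\sigma+\nabla_y\Phi\,\tau)^T\big\rangle\geq\kappa.
\end{align*}
The function $\Lambda$ is smooth and nonnegative, with $\kappa|v|^2-K\leq\Lambda(x,v)\leq K(1+|v|^2)$. The quasipotential is Lipschitz, its increment along a path is at most the action, and $H(x,\nabla V)\leq0$ almost everywhere.
\end{lemma}

\begin{proof}
The eigenvalue equation reads
\begin{align*}
H=f\cdot\nabla_yu+\tfrac12\tau\tau^T:\nabla_y^2u+p\cdot c+\tfrac12|\sigma^Tp+\tau^T\nabla_yu|^2.
\end{align*}
Its linearization in $u$ is $\mathcal G$, which has invariant density $\varphi\varphi^*$. One differentiation in $p$ gives the Poisson equation. A second, followed by integration against $\varphi\varphi^*$, gives $H_{pp}$, and Condition \ref{C1} bounds it below. At a maximum point of $u$ we find $H\leq K(1+|p|^2)$. Since $H(x,0)=0$ and $\bar c$ is bounded, the claims on $\Lambda$ follow. Concatenating paths gives the bound on increments of $V$, and applying it to short segments gives the other two claims.
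\end{proof}

We shall use Young's inequality in the form
\begin{align}
\Lambda(x,v)\geq\nabla S\cdot v-H_S,\quad\text{with equality only for }v=v_S.\label{young}
\end{align}
The linearization of Hamilton's equations at $(x_\pm,0)$ is $\dot x=J_\pm x+\bar q(x_\pm)p$, $\dot p=-J_\pm^Tp$, which is hyperbolic. The stable and unstable manifolds are smooth, immersed, contractible Lagrangian manifolds contained in $\{H=0\}$. On each of them $p\cdot dx$ is exact, and its integral along an orbit is the action.

\begin{lemma}\label{L:local}
(i) For small $\rho$, the set $\{V\leq4\rho\}$ is a convex neighborhood of $x_-$ that shrinks to $x_-$ with $\rho$. On it, $V$ is smooth and uniformly convex, the graph of $\nabla V$ is the local unstable manifold of $(x_-,0)$, $H_V=0$, and $v_V\cdot\nabla V\geq\kappa V$. Moreover $\nabla^2V(x_-)=P_-$ and $F(x_-)=0$.

(ii) Near $x_+$, the local stable manifold of $(x_+,0)$ is the graph of $-\nabla W$, where $W=\xi^2/2$, $\xi$ is smooth, $\nabla\xi(x_+)=\ell$ and $O=\{\xi<0\}$. The field $w=v_{-W}$ has Jacobian $J_+-\bar q(x_+)\ell\ell^T$ at $x_+$, whose eigenvalues are $-\lambda$ and the stable eigenvalues of $J_+$. Moreover $\omega_{-W}(x_+)=-\lambda$ and $w\cdot\nabla\xi=(-\lambda+O(|x-x_+|))\xi$.
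\end{lemma}

\begin{proof}
(i) We have $J_-P_-^{-1}+P_-^{-1}J_-^T+\bar q(x_-)=0$, so the unstable subspace is the graph of $P_-$. The local unstable manifold is therefore the graph of $\nabla V_-$ over a closed ball, where $V_-$ is uniformly convex and $V_-(x_-)=0$. Since $H$ vanishes at both $p=0$ and $p=\nabla V_-$, uniform convexity gives $v_{V_-}\cdot\nabla V_-\geq\kappa|\nabla V_-|^2$.

Let $s>0$ be the minimum of $V_-$ on the boundary of the ball. By (\ref{young}), $V\geq\min(V_-,s)$ in the ball and $V\geq s$ outside it. Backward orbits of $v_{V_-}$ show that $V\leq V_-$ on $\{V_-<s\}$. So any $\rho<s/4$ will do. Finally, (\ref{omega}) gives $F(x_-)=\tr J_-+\frac12\bar q(x_-):P_-$, which vanishes by the equation for $P_-^{-1}$.

(ii) The graph of $-\ell\ell^T$ is invariant under the linearized flow, which acts on it as $L=J_+-\bar q(x_+)\ell\ell^T$. We have $L^T\ell=-\lambda\ell$, and $L=J_+$ on $\ell^\perp$. So this graph is the stable subspace, and $W$ exists with $W(x_+)=0$ and $\nabla^2W(x_+)=\ell\ell^T$.

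On $\{p=0\}$ the Hamiltonian flow is that of $\bar c$. Hence $\nabla W$, and so $W$, vanishes on the separatrix. If $s$ is a defining function of the separatrix, Taylor's formula gives $W=s^2W_1$ with $W_1$ smooth and positive, and we put $\xi=\pm s\sqrt{2W_1}$. On $\{\xi=0\}$ the field $w=\bar c$ is tangent to the separatrix. So $w\cdot\nabla\xi/\xi$ is smooth, and it equals $-\lambda$ at $x_+$ because $L^T\ell=-\lambda\ell$. The value of $\omega_{-W}(x_+)$ follows from (\ref{omega}).
\end{proof}

\begin{lemma}\label{L:strict}
There is a smooth function $S_0$ with $H_{S_0}\leq-\kappa\dist(x,\{x_\pm\})^2$ on $\bar D$, $\nabla S_0(x_\pm)=0$, and $\bar q(x_+):\nabla^2S_0(x_+)<0$.
\end{lemma}

\begin{proof}
By hyperbolicity there is a smooth $U_1$, quadratic near $x_\pm$, with $\bar c\cdot\nabla U_1\leq-|x-x_\pm|^2$ there. For large $K$, the function $U_2=U_1+KU_0$ satisfies $\bar c\cdot\nabla U_2\leq-\kappa\dist(x,\{x_\pm\})^2$ on $\bar D$. Near $x_+$, convexity and $H(x,-\nabla W)=0$ give $\bar c\cdot\nabla W\geq0$. Let $\chi_0\geq0$ be a cutoff supported there and equal to $1$ near $x_+$, and put
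\begin{align*}
U=U_2-\delta\chi_0\tanh(RW/\delta).
\end{align*}
Its Hessian at $x_+$ is $\nabla^2U_2-R\ell\ell^T$, so $\bar q:\nabla^2U<0$ at $x_+$ for large $R$. Also $\bar c\cdot\nabla U\leq\bar c\cdot\nabla U_2+\delta|\bar c\cdot\nabla\chi_0|$, so the quadratic bound persists for small $\delta$. Since $\bar c\cdot\nabla U$ is maximal at $x_\pm$, we have $J_\pm^T\nabla U(x_\pm)=0$, and so $\nabla U(x_\pm)=0$. As $H(x,s\nabla U)\leq s\,\bar c\cdot\nabla U+Ks^2|\nabla U|^2$ for $0<s\leq1$, we may take $S_0=sU$ with $s$ small.
\end{proof}

\subsection*{A.2 Lemmata on the Instanton}

\begin{lemma}\label{L:instanton}
(i) An instanton lifts to an orbit $(\gamma_t,p_t)$ from $(x_-,0)$ to $(x_+,0)$, and $V(\gamma_t)$ is strictly increasing. For all $t$, the tangent spaces of the unstable and stable manifolds at $(\gamma_t,p_t)$ are graphs of symmetric solutions $P_t$ and $-N_t$ of (\ref{riccati}). Moreover $Q_t\geq0$, $Q_t\dot\gamma_t=0$ and $\dot\gamma_t\neq0$.

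(ii) Assume Condition \ref{C3} and fix $t_0$. The functions $W=\xi^2/2$ and $\xi$ extend smoothly to an open set $\Omega$ with $\gamma([t_0,\infty])\subset\Omega\subset D$, so that the graph of $-\nabla W$ is a piece of the stable manifold containing $(\gamma_t,p_t)$ for $t\geq t_0$. We have $\Omega\cap O=\{\xi<0\}$ and $\Omega\cap\partial O=\{\xi=0\}$. Forward $w$-orbits stay in $\Omega$ and converge to $x_+$. Finally, $V+W\geq\Delta$ on $\Omega$, with equality on $\gamma([t_0,\infty])$ and nowhere outside $\gamma([-\infty,\infty])$.
\end{lemma}

\begin{proof}
(i) The total action of $\gamma$ equals the total increment of $V$. By Lemma \ref{L:H}, the same is then true on every interval, so each piece of $\gamma$ minimizes the action between its endpoints. By Tonelli's regularity theorem for autonomous Lagrangians \cite[Chapter 6]{CS}, $\gamma$ is smooth and lifts to a Hamiltonian orbit. By minimality and the equality case of (\ref{young}), $p_t=\nabla V(\gamma_t)$ near $-\infty$ and $p_t=-\nabla W(\gamma_t)$ near $+\infty$. The orbit does not meet the invariant set $\{p=0\}$. Hence $\frac d{dt}V(\gamma_t)=p_t\cdot H_p>0$, by strict convexity and $H(\gamma_t,p_t)=H(\gamma_t,0)=0$.

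Suppose that the tangent space of the stable manifold is the graph of $-N_t$ for all $t>t_*$, with $t_*$ finite. Then $-N_t$ solves (\ref{riccati}) for these $t$. Near $(\gamma_t,p_t)$ the manifold is the graph of $-\nabla W^t$, where $W^t(x)$ is the action of an orbit from $x$ to $x_+$. The function
\begin{align*}
x\longmapsto V(\gamma_{t-1})+\int_{t-1}^t\Lambda\big(\gamma_s+(s-t+1)x,\ \dot\gamma_s+x\big)ds+W^t(\gamma_t+x)
\end{align*}
is at least $\Delta$ and equals $\Delta$ at $x=0$. Its Hessian there is nonnegative, so $N_t\geq-K$ on $(t_*,t_*+1]$. Dropping the nonnegative term $NH_{pp}N$ in (\ref{riccati}) and integrating backward gives $N_t\leq K$ on the same interval. The tangent space at $t_*$ is thus a graph, and so are the nearby ones. Hence $N_t$ exists for all $t$. The same argument with time reversed applies to $P_t$.

The sum of the two local action functions is at least $\Delta$ and equals $\Delta$ at $\gamma_t$, so $Q_t\geq0$. The nonzero vector $(\dot\gamma_t,\dot p_t)$ is tangent to both manifolds. This gives $\dot p_t=P_t\dot\gamma_t=-N_t\dot\gamma_t$, and in particular $\dot\gamma_t\neq0$.

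(ii) The projection of the stable manifold to $\R^d$ is injective on the compact arc $\{(\gamma_t,p_t):t_0\leq t\leq\infty\}$, and it is a local diffeomorphism at each point of the arc. It is therefore a diffeomorphism from a neighborhood of the arc onto an open set $\Omega_0$, and this defines $W$. Since $\gamma(\R)\subset\{V<\Delta\}\subset O$, we may shrink $\Omega_0$ to the union of a small ball around $x_+$ and an open subset of $O\cap\{W>0\}$. On the latter put $\xi=-\sqrt{2W}$. Let $\Omega$ be the open set of points whose forward $w$-orbits stay in $\Omega_0$ and converge to $x_+$. As $W(x)$ is the action of that orbit, $V+W\geq\Delta$, with equality along the arc.

Suppose that $V(x)+W(x)=\Delta$. If $W(x)=0$, then $x\in\partial O$, so $x=x_+$. Otherwise $V(x)<\Delta$. Take minimizing paths for $V(x)$ that end at time $0$, and extend them to the past by the constant $x_-$. By coercivity and lower semicontinuity, a subsequence converges locally uniformly to a path $x_t$, $t\leq0$, of action at most $V(x)$. This path is uniformly continuous and satisfies $V(x_t)\leq V(x)$, so it stays in $O$ and away from $x_+$. By (\ref{young}) with $S=S_0$, we have $\int\dist(x_t,\{x_\pm\})^2dt<\infty$, whence $x_t\to x_-$. Followed by the $w$-orbit of $x$, this path is an instanton. By uniqueness, $x$ lies on $\gamma$.
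\end{proof}

\begin{lemma}\label{L:flux}
Assume Condition \ref{C3}. The limit (\ref{Kdef}) exists in $(0,\infty)$, and (\ref{flux}) holds.
\end{lemma}

\begin{proof}
Put $\Gamma_t=H_{px}+\frac12H_{pp}(P_t-N_t)$. By (\ref{riccati}) and Lemma \ref{L:instanton}, $\dot Q=-\Gamma^TQ-Q\Gamma$ and $\ddot\gamma=\Gamma\dot\gamma$. Let $\Pi_t$ solve $\dot\Pi=\Gamma\Pi$, with $\Pi_{t_0}$ the identity. Then $\dot\gamma_t=\Pi_t\dot\gamma_{t_0}$ and $Q_t=\Pi_t^{-T}Q_{t_0}\Pi_t^{-1}$, so the adjugates satisfy
\begin{align*}
\adj Q_t=(\det\Pi_t)^{-2}\,\Pi_t(\adj Q_{t_0})\Pi_t^T.
\end{align*}
Since $\adj Q_t=\det'Q_t\,\dot\gamma_t\dot\gamma_t^T/|\dot\gamma_t|^2$, the quantity $|\dot\gamma_t|/\sqrt{\det'Q_t}$ is a constant multiple of $\det\Pi_t=\exp\int_{t_0}^t\tr\Gamma$.

By Lemma \ref{L:crossing}, $A_0(\gamma_t)$ solves a homogeneous linear equation and is positive for large $t$, hence for all $t\geq t_0$. By (\ref{omega}) and (\ref{Fdef}),
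\begin{align*}
\frac d{dt}\log\big(C_tA_0(\gamma_t)\big)=-F_t+\tfrac12H_{pp}:N_t-\beta=-\tr\Gamma_t.
\end{align*}
So the left side of (\ref{flux}) is a positive constant $I$.

Along $\gamma$ we have $p_t=-\xi\nabla\xi$ and $\Delta-V=\xi^2/2$. Thus $\tilde P_t=Q_t-\nabla\xi\nabla\xi^T=P_t+\xi\nabla^2\xi$. As $\det Q_t=0$,
\begin{align}
\det\tilde P_t=-\nabla\xi\cdot(\adj Q_t)\nabla\xi=-\det{}'Q_t\;\dot\xi^2/|\dot\gamma_t|^2.\label{detP}
\end{align}
It follows that
\begin{align*}
\frac{2\pi}\lambda\sqrt{\frac{|\det\tilde P_t|}{\det P_-}}\;\frac1{C_t}=\frac{|\dot\xi|A_0(\gamma_t)}{\lambda I}\longrightarrow\frac1I,
\end{align*}
because $\dot\xi/\xi\to-\lambda$ and $|\xi|A_0\to1$.
\end{proof}

\subsection*{A.3 Rough Exponential Bounds}

\begin{lemma}\label{L:rough}
(i) Uniformly in $z\in\{V\leq\Delta/2\}$,
\begin{align*}
\int e^{V/\e}d\nu_z+\frac{\E_ze^{V(X_T)/\e}}{m(z)}\leq e^{o(1)/\e}.
\end{align*}
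(ii) If $\rho$ is small enough, the hitting time $T'$ of $\{V=4\rho\}\cup\partial\cD$ satisfies $\E_zT'\leq Ke^{\Delta/(2\e)}$ for all $z\in\cD\times\T$ and small $\e$.
\end{lemma}

\begin{proof}
Call a smooth function $S$ admissible if $H_S<0$ on $\bar D\setminus\{x_\pm\}$ and $\nabla S$ is a positive constant multiple of $\nabla S_0$ near $x_\pm$. Then $\omega_S(x_+)<0$ by (\ref{omega}) and Lemma \ref{L:strict}. Let $\Psi_S=e^{S/\e}u$ be given by Lemma \ref{L:expansion} with $A=1$. It is comparable to $e^{S/\e}$, and $\cA\Psi_S=(\e^{-1}H_S+\omega_S+O(\e))\Psi_S$. So for any neighborhood $\mathcal U$ of $x_-$ and small $\e$,
\begin{align}
\cA\Psi_S\leq-\kappa\Psi_S+K\Psi_S1_{\mathcal U}\quad\text{on }\bar D\times\T.\label{lyap}
\end{align}

(i) Fix $0<\delta<\Delta/4$. We construct an admissible $S$ with $|S-V|\leq\delta$ on $\bar D$. Choose a smooth $g$ with $0\leq g'\leq1$ and $|g(s)-s|\leq\delta/2$ that is constant near $0$ and near $\Delta$. By convexity, $H(x,\nabla(g\circ V))\leq0$ almost everywhere. Let $V_h$ be a mollification of $g\circ V$ at scale $h$. By Jensen's inequality $H_{V_h}\leq Kh$ on $\bar D$, and for small $h$ the gradient of $V_h$ vanishes on fixed neighborhoods of $x_\pm$. By convexity again, $S=(1-s)V_h+sS_0$ has the required properties if first $s>0$ and then $h$ are taken small.

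Apply (\ref{dynkin}) and (\ref{lyap}) with $\mathcal U=\{V<\delta\}$. This gives
\begin{align*}
\frac{\E_z\Psi_S(Z_T)-\Psi_S(z)}{m(z)}+\kappa\int\Psi_S\,d\nu_z\leq Ke^{2\delta/\e}.
\end{align*}
Since $V\geq\Delta$ on $\partial\cD$, we have $\Psi_S(z)\leq\frac12\Psi_S(Z_T)$ for small $\e$. The left side of (i) is therefore at most $Ke^{3\delta/\e}$, and $\delta$ is arbitrary.

(ii) If $z\in\{V>4\rho\}$, use $S=sS_0$ with $s\in(0,1)$ so small that the oscillation of $S$ on $\bar D$ is at most $\Delta/2$. By (\ref{lyap}) with $\mathcal U=\{V<\rho\}$ and Dynkin's formula up to time $T'$,
\begin{align*}
\E_zT'\leq K\max\Psi_S/\min\Psi_S\leq Ke^{\Delta/(2\e)}.
\end{align*}
If $z\in\{V\leq4\rho\}$, use $S=p_0\cdot x$, with $p_0$ chosen so that $H(\cdot,p_0)\geq1$. Then $\cA\Psi_S\geq\Psi_S$ for small $\e$. The same bound follows, with the extrema taken over $\{V\leq4\rho\}$, once $\rho$ is so small that the oscillation of $S$ on this set is at most $\Delta/2$.
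\end{proof}

\begin{thebibliography}{99}

\bibitem{BLM} J.-F. Bony, D. Le Peutrec and L. Michel, Eyring--Kramers law for Fokker--Planck type differential operators, \textit{J. Eur. Math. Soc.} 27 (2025).

\bibitem{BGTV} F. Bouchet, T. Grafke, T. Tangarife and E. Vanden-Eijnden, Large deviations in fast-slow systems, \textit{J. Stat. Phys.} 162 (2016), 793--812.

\bibitem{BR} F. Bouchet and J. Reygner, Generalisation of the Eyring--Kramers transition rate formula to irreversible diffusion processes, \textit{Ann. Henri Poincar\'e} 17 (2016), 3499--3532.

\bibitem{BEGK} A. Bovier, M. Eckhoff, V. Gayrard and M. Klein, Metastability in reversible diffusion processes I, \textit{J. Eur. Math. Soc.} 6 (2004), 399--424.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, \textit{J. Funct. Anal.} 22 (1976), 366--389.

\bibitem{CS} P. Cannarsa and C. Sinestrari, \textit{Semiconcave Functions, Hamilton--Jacobi Equations, and Optimal Control}, Birkh\"auser, 2004.

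\bibitem{Day} M. V. Day, Recent progress on the small parameter exit problem, \textit{Stochastics} 20 (1987), 121--150.

\bibitem{Evans} L. C. Evans, The perturbed test function method for viscosity solutions of nonlinear PDE, \textit{Proc. Roy. Soc. Edinburgh A} 111 (1989), 359--375.

\bibitem{FS} A. Fathi and A. Siconolfi, Existence of $C^1$ critical subsolutions of the Hamilton--Jacobi equation, \textit{Invent. Math.} 155 (2004), 363--388.

\bibitem{FW} M. I. Freidlin and A. D. Wentzell, \textit{Random Perturbations of Dynamical Systems}, 3rd ed., Springer, 2012.

\bibitem{GS} S. Gailus and K. Spiliopoulos, Discrete-time statistical inference for multiscale diffusions, arXiv:1709.02223 (2017).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \textit{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{HKN} B. Helffer, M. Klein and F. Nier, Quantitative analysis of metastability in reversible diffusion processes via a Witten complex approach, \textit{Mat. Contemp.} 26 (2004), 41--85.

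\bibitem{HS} B. Helffer and J. Sj\"ostrand, Multiple wells in the semi-classical limit I, \textit{Comm. Partial Differential Equations} 9 (1984), 337--408.

\bibitem{Kifer} Y. Kifer, Large deviations and adiabatic transitions for dynamical systems and Markov processes in fully coupled averaging, \textit{Mem. Amer. Math. Soc.} 201 (2009); arXiv:0710.2405.

\bibitem{LMS} C. Landim, M. Mariani and I. Seo, Dirichlet's and Thomson's principles for non-selfadjoint elliptic operators with application to non-reversible metastable diffusion processes, \textit{Arch. Ration. Mech. Anal.} 231 (2019), 887--938.

\bibitem{LM} D. Le Peutrec and L. Michel, Sharp spectral asymptotics for nonreversible metastable diffusion processes, \textit{Probab. Math. Phys.} 1 (2020), 3--53.

\bibitem{LMN} D. Le Peutrec, L. Michel and B. Nectoux, Eyring--Kramers formula for the mean exit time of non-Gibbsian elliptic processes: the non characteristic boundary case, preprint (2025).

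\bibitem{LeeSeo} J. Lee and I. Seo, Non-reversible metastable diffusions with Gibbs invariant measure I: Eyring--Kramers formula, \textit{Probab. Theory Related Fields} 182 (2022), 849--903.

\bibitem{MS} R. S. Maier and D. L. Stein, Limiting exit location distributions in the stochastic exit problem, \textit{SIAM J. Appl. Math.} 57 (1997), 752--790.

\bibitem{MatS} B. J. Matkowsky and Z. Schuss, The exit problem for randomly perturbed dynamical systems, \textit{SIAM J. Appl. Math.} 33 (1977), 365--382.

\bibitem{NC} J. Newby and J. Chapman, Metastable behavior in Markov processes with internal states, \textit{J. Math. Biol.} 69 (2014), 941--976.

\bibitem{Spil} K. Spiliopoulos, Large deviations and importance sampling for systems of slow-fast motion, \textit{Appl. Math. Optim.} 67 (2013), 123--161.

\end{thebibliography}

\end{document}
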